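\documentclass{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\spp}{\mathfrak{sp}}
\newcommand{\Mss}{\mathcal{M}_g^{\rm ss}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
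\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Spec}{Spec}

\title{Isolated points of the supersingular locus\\ of the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every $g\geq 9$ the curve $y^2=x^{2g+1}-1$ is an isolated point of the supersingular locus of $\M_g$ in all but finitely many of the characteristics in which it is supersingular. The bound on the genus is sharp. It follows that the analog for curves of Oort's conjecture on generic automorphism groups fails in every genus $g\geq 9$. This answers a question of Chang, Dragutinovi\'c, Groen, Lin, Pacheco-Tallaj and Singhal.
\end{abstract}

\section{Introduction}

Fix an algebraically closed field $k$ of characteristic $p>0$. A smooth curve over $k$ is \emph{supersingular} if its Jacobian is isogenous to a power of a supersingular elliptic curve. These curves form a closed subset $\Mss$ of the moduli space $\M_g$, and this paper concerns its irreducible components.

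The corresponding locus in $\A_g$ is well understood. It is pure of dimension $\lfloor g^2/4\rfloor$ by \cite{LO}. For $p>2$, the generic point of each of its components has automorphism group $\{\pm1\}$; this is Oort's conjecture, proved in \cite{Vie} and \cite{KY}. Since $\A_g$ is smooth, every component of $\Mss$ has dimension at least
\begin{equation}\label{eq:expected}
3g-3-\frac{g(g+1)}2+\left\lfloor\frac{g^2}{4}\right\rfloor .
\end{equation}
This number equals $1,2,3,3,3,2,1$ for $g=2,\dots,8$, and it is negative for $g\geq9$.

Much less is known for curves. Supersingular curves exist in every genus when $p=2$ \cite{GV95}, in genus $4$ for every $p$ \cite{KHS}, and in genus $5$ for every odd $p$ \cite{Five}. In \cite{Dra}, the analog of Oort's conjecture is proved for $g=4$ and $p>2$: the generic curve of each component of $\M_4^{\rm ss}$ has no non-trivial automorphism. In their study of double covers of an elliptic curve, Chang, Dragutinovi\'c, Groen, Lin, Pacheco-Tallaj and Singhal raise the question of whether this fails for any pair $(p,g)$ with $g\geq5$ \cite[Section~4]{CDG}. Supersingular curves with many automorphisms are easy to write down. The difficulty is to show that they cannot be deformed to supersingular curves without automorphisms.

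The closest earlier result is due to Urbanik and Yang \cite{UY}. For $g\geq16$, they show that the union over all $p$ of the positive-dimensional parts of $\Mss$ is not Zariski dense, and that the complex fiber of its closure lies in finitely many proper Shimura subvarieties of $\A_g$. This does not decide whether any given curve is isolated. Moreover, the standard supersingular curves in large characteristic have complex multiplication, so they do lie on proper Shimura subvarieties.

Our main result determines a component of $\Mss$ in every genus for which \eqref{eq:expected} is negative. Consider the hyperelliptic curve of genus $g$
\[ C_g:\ y^2=x^{2g+1}-1 . \]
For odd $p$, it is supersingular whenever $-1$ is a power of $p$ modulo $2g+1$.

\begin{theorem}\label{thm:main}
Let $g\geq9$. There is a constant $p_0(g)$ such that, if $p>p_0(g)$ and $C_g$ is supersingular in characteristic $p$, then $C_g$ is an isolated point of $\Mss$.
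\end{theorem}

The theorem rules out all supersingular deformations, whether hyperelliptic or not. It has the following consequences.

\begin{corollary}\label{cor:main}
\leavevmode
\begin{enumerate}
\item Let $g\geq2$. Then $\Mss$ has an isolated point in some characteristic if and only if $g\geq9$.
\item Let $g\geq9$. For all sufficiently large $p\equiv-1\pmod{2g+1}$, there is a component of $\Mss$ whose generic curve is superspecial and has an automorphism of order $4g+2$.
\item Let $b$ be any integer. For all $p$ in a set of density $1$, there are a genus $g$ and a component of $\Mss$ whose generic curve has more than $b$ automorphisms.
\end{enumerate}
\end{corollary}

The constant $p_0(g)$ is not effective. We do not decide the automorphism question for $5\leq g\leq8$, nor the question of \cite{CDG} on the existence of supersingular bielliptic curves in general genus.

\subsection{Structure of this paper}

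The idea of bounding supersingular families in large characteristic by a transcendence theorem for complex periods comes from \cite{UY}. To use it at a CM point, we have to control every Shimura subvariety through that point.

In Section~\ref{sec:torelli}, we work over $\C$. We show that a proper Shimura subvariety of dimension $n$ through $\Jac(C_g)$ meets the Torelli locus there in dimension at most $\lceil n/2\rceil$. In Section~\ref{sec:flags}, we work in characteristic $p$. We attach a horizontal flag to a supersingular family in such a subvariety, and show that this flag imposes at least $\lceil n/2\rceil$ conditions on the Hodge filtration. In Section~\ref{sec:proof}, the Ax--Schanuel theorem of \cite{MPT} shows that these two bounds leave no room for a family.

\section{The Torelli locus near $C_g$}\label{sec:torelli}

Put $m=2g+1$, $C=C_g$ and $H=H^1(C(\C),\Q)$. The automorphism $x\mapsto\zeta_mx$ decomposes $H_\C$ into lines $H_a$ with eigenvalue $\zeta_m^a$, for $0\neq a\in\Z/m\Z$. For $1\leq a\leq g$, the line $H_a$ is spanned by $\omega_a=x^{a-1}dx/y$. Set $\varepsilon_a=\frac12$ and $\varepsilon_{-a}=-\frac12$ for $1\leq a\leq g$.

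For a unit $t$ modulo $m$, let $\eta_t$ be the operator that acts on $H_a$ by $\varepsilon_{ta}$. The group $\mathrm{Aut}(\C)$ acts on $H\otimes\C$ and permutes the lines $H_a$ through the cyclotomic character. Hence the $\eta_t$ are the conjugates of the Hodge grading $\eta_1$, and they lie in the complexified Lie algebra of the Mumford--Tate group of $H$.

Using the basis $\omega_1,\dots,\omega_g$, we identify $\spp(H)^{-1,1}\subset\Hom(H^{1,0},H^{0,1})$ with the space of symmetric $g\times g$ matrices. The Hodge filtration of a small deformation of $C$ is the graph of such a matrix. This defines the local period map $\mathcal T$ on the Kuranishi space of $C$.

\begin{definition}
A \emph{Hodge subalgebra} is a semisimple $\Q$-Lie subalgebra $\g\subseteq\spp(H)$ that is also a sub-Hodge structure. Write $\p=\g^{-1,1}$, and define
\[
n(\g)=\dim\p,\qquad d(\g)=\dim_C\mathcal T^{-1}(\p),\qquad
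c(\g)=\begin{cases} n(\g)-\lfloor g^2/4\rfloor&\text{if }\g=\spp(H),\\ \lceil n(\g)/2\rceil&\text{otherwise.}\end{cases}
\]
\end{definition}

Near the point $H^{1,0}$, the graphs of the elements of $\p$ make up its orbit under the group with Lie algebra $\g_\C$. So $d(\g)$ is the local dimension of the intersection of the Torelli locus with this orbit. The goal of this section is the following estimate.

\begin{proposition}\label{prop:torelli}
If $g\geq9$, then $d(\g)\leq c(\g)$ for every Hodge subalgebra $\g$.
\end{proposition}

If $\p$ contains all symmetric matrices, then $\g=\spp(H)$, and the proposition holds because \eqref{eq:expected} is negative. For the rest of the section we assume that $g\geq 9$ and that $\p$ is a proper subspace. Writing $n=n(\g)$ and $d=d(\g)$, we must prove
\begin{equation}\label{eq:goal}
2d\leq n+1 .
\end{equation}

\subsection{The structure of $\p$}

For $1\leq a,b\leq g$, let $E_{a,b}$ be the elementary symmetric matrix supported at $(a,b)$ and $(b,a)$. For $2\leq s\leq2g$, let $\p_s\subseteq\p$ consist of the matrices supported on the antidiagonal $a+b=s$. This antidiagonal has
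\[ L_s=\lfloor\min(s,\,2g+2-s)/2\rfloor \]
unordered positions. When $s=2i$, we label them $(i-j,i+j)$ with $0\leq j<L_s$, and we divide them into three \emph{parts}: $j=0$, $j$ odd, and $j$ even and positive.

\begin{lemma}\label{lem:split}
\leavevmode
\begin{enumerate}
\item We have $\p=\bigoplus_s\p_s$.
\item If $T\in\p_{2i}$, then the restriction of $T$ to each of the three parts lies in $\p$.
\item If the non-zero entries of $T\in\p_s$ have equal absolute values, then $E_{a,b}\in\p$ whenever $T_{ab}\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $\g$ is rational, $\p$ is stable under each $\ad\eta_t$, which multiplies $E_{a,b}$ by $-(\varepsilon_{ta}+\varepsilon_{tb})$. The binary expansion of $a/m$ gives
\begin{equation}\label{eq:binary}
\frac am=\frac12-\sum_{j\geq0}2^{-j-1}\varepsilon_{2^ja}\qquad(0<a<m).
\end{equation}
So the function $t\mapsto\varepsilon_{ta}+\varepsilon_{tb}$ determines $a+b$, which proves (1). This function has no zero if and only if $\varepsilon_{ta}=\varepsilon_{tb}$ for all $t$, that is, by \eqref{eq:binary}, if and only if $a=b$. For $t=2^{-1}$ and $1\le a\le g$, we have $\varepsilon_{ta}=(-1)^a/2$. These two facts prove (2).

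The forms $\omega_a$ are orthogonal for the Hodge metric. Put $\rho_a=\|\omega_a\|^2$. Since $\omega_a^2=\omega_{a-1}\omega_{a+1}$ and $|x|$ is not constant, the Cauchy--Schwarz inequality gives $\rho_a^2<\rho_{a-1}\rho_{a+1}$. Hence $\rho_a\rho_{s-a}$ is strictly increasing in $|2a-s|$. For $T\in\p_s$, the operator $\ad[T,\overline T]$ preserves $\p_s$. Up to a non-zero constant, it multiplies the $(a,b)$ entry by $|T_{ab}|^2/(\rho_a\rho_b)$. Under the hypothesis of (3), these eigenvalues are distinct on the unordered positions in the support of $T$, and (3) follows.
\end{proof}

For distinct non-zero $a,b\in\Z/m\Z$, let $X_{a,b}\in\spp(H_\C)$ be a root vector that maps $H_b$ onto $H_a$ and $H_{-a}$ onto $H_{-b}$. Write $a\sim b$ if $a=b$ or $X_{a,b}\in\g_\C$. Since $\g_\C$ is stable under $\mathrm{Aut}(\C)$, we have
\begin{equation}\label{eq:galois}
a\sim b\ \Longrightarrow\ ta\sim tb\qquad\text{for every unit }t.
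\end{equation}
The relation is symmetric because $X_{-a,-b}$ is proportional to $X_{b,a}$. It is transitive because $[X_{a,b},X_{b,c}]$ is a non-zero multiple of $X_{a,c}$ for $a\neq c$. Thus it is an equivalence relation, and the units equivalent to $1$ form a group. Note that $E_{a,b}\in\p$ if and only if $a\sim-b$.

\subsection{The period map to second order}

For a symmetric matrix $T$, define
\[ (\Delta T)_{ij}=T_{i+1,j-1}-2T_{ij}+T_{i-1,j+1}\qquad(2\leq i,j\leq g-1). \]
The kernel of $\Delta$ consists of the Hankel matrices, which are those that are constant along each antidiagonal.

Decompose $H^1(C,T_C)=V^+\oplus V^-$ under the hyperelliptic involution $\iota$. The differential of $\mathcal T$ is dual to multiplication of $1$-forms. So it kills $V^-$, and it identifies $V^+$ with the Hankel matrices. The quadratic differentials $x^{i-2}dx^2/y$ give coordinates $u_i$ on $V^-$, for $2\leq i\leq g-1$. The next lemma is an explicit form of the local Torelli theorem of \cite{OS}.

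\begin{lemma}\label{lem:hessian}
The differential of $(\Delta\mathcal T)_{ij}$ vanishes at $C$. The restriction of its Hessian to $V^-$ is $u_iu_j$, up to a non-zero constant independent of $i$ and $j$.
\end{lemma}

\begin{proof}
Let $Q(x,x')=\sum Q_{ab}x^{a-1}x'^{\,b-1}$ be a symmetric polynomial of the form $(x-x')^2Q_0(x,x')$. Since $\sum Q_{ab}\omega_a\omega_b=0$, the function $\sum Q_{ab}\mathcal T_{ab}$ has a critical point at $C$.

Consider Schiffer variations at two distinct points $P,P'$. Up to universal non-zero constants, the classical variational formulas read
\[ \partial_P\mathcal T_{ab}=\omega_a(P)\omega_b(P),\qquad \partial_{P'}\omega_a(P)=\omega_a(P')B(P,P'). \]
Here $B$ is a symmetric bidifferential whose only pole is a double pole of biresidue $1$ along the diagonal; compare \cite{CPT}. Schiffer variations span $H^1(C,T_C)$. So the Hessian, viewed in $\mathrm{Sym}^2H^0(C,\Omega_C^{\otimes2})$, is a fixed non-zero multiple of
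\[ Q(x,x')\,\frac{dx\,dx'}{yy'}\,B(P,P'). \]
The sum $B(P,P')+B(P,\iota P')$ descends to $\mathbb P^1$ in the variable $P'$, and therefore equals $dx\,dx'/(x-x')^2$. Hence the part of the displayed tensor that is anti-invariant in $P'$ is $\frac12Q_0(x,x')\,dx^2dx'^2/(yy')$. Now take for $Q_0$ the symmetrization of $x^{i-2}x'^{\,j-2}$.
\end{proof}

Let $\K$ be the set of $s$ with $\dim\p_s=L_s$, and put $h=\#\K$. By Lemma~\ref{lem:split}(1) and (3), the Hankel matrices in $\p$ form a space of dimension $h$. Let $I$ be the set of $i\in\{2,\dots,g-1\}$ for which $\p_{2i}$ contains a matrix of the form
\begin{equation}\label{eq:tent}
T_{i-j,i+j}=\alpha+j\qquad(0\leq j<L_{2i})
\end{equation}
with $\alpha\in\C$.

\begin{lemma}\label{lem:cone}
There is an integer $e\geq0$ such that
\[ d\leq h+e,\qquad h+\frac{e(e+1)}2\leq n,\qquad e\leq\#I. \]
\end{lemma}

\begin{proof}
Let $e$ be the dimension of the closed cone $U=\{u\in V^-:(u_iu_j)\in\Delta\p\}$. Choose coordinates $(v,u)\in V^+\oplus V^-$ on the Kuranishi space, and give $v$ weight $2$ and $u$ weight $1$. Then $\mathcal T=v+q(u)$ modulo terms of weight at least $3$, where $q$ is quadratic. By Lemma~\ref{lem:hessian}, $\Delta q(u)$ is a fixed non-zero multiple of $(u_iu_j)$. The weighted tangent cone of $\mathcal T^{-1}(\p)$ has dimension $d$ and lies in $\{v+q(u)\in\p\}$. This set maps onto $U$ with fibers of dimension $h$, which gives the first inequality.

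Some $e$ of the coordinates $u_i$ are algebraically independent on a component of $U$. Their pairwise products are linearly independent there, so $n-h=\dim\Delta\p\geq e(e+1)/2$.

By Lemma~\ref{lem:split}(1), $U$ is stable under $(u_i)\mapsto(\tau^iu_i)$ for $\tau\in\C^*$. Suppose the first non-zero coordinate of $u\in U$ is $u_i$. Rescaling and letting $\tau\to0$, we see that $U$ contains the $i$th coordinate axis, and this means that $i\in I$. So the linear forms $u_i$ with $i\in I$ have no common zero on $U-\{0\}$. Hence $e\leq\#I$.
\end{proof}

\subsection{Counting dimensions}

Lemma~\ref{lem:cone} gives two criteria for \eqref{eq:goal}. For $h\geq1$, let $e(h)$ be the largest integer $e'$ with $(e'-1)(e'-2)/2<h$, and put $f(h)=2h+2e(h)-1$. This is an increasing function of $h$.

\begin{lemma}\label{lem:crit1}
If $h\geq1$ and $n\geq f(h)$, then \eqref{eq:goal} holds.
\end{lemma}

\begin{proof}
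If $e\leq e(h)$, then $2d\leq f(h)+1\leq n+1$. Otherwise
\[ n+1\geq h+\frac{e(e+1)}2+1=h+\frac{(e-1)(e-2)}2+2e\geq2h+2e\geq2d.\qedhere \]
\end{proof}

For the second criterion, put $n_s=\dim\p_s$. Let $d_s\in\{0,1,2\}$ count how many of the conditions $s\in\K$ and $s/2\in I$ hold, and put $\delta_s=2d_s-n_s$. Since $d\leq h+\#I$, inequality \eqref{eq:goal} follows from
\begin{equation}\label{eq:crit2}
\sum_s\delta_s\leq1 .
\end{equation}

\begin{lemma}\label{lem:delta}
\leavevmode
\begin{enumerate}
\item Let $s$ be odd. Then $\delta_s=2-L_s$ if $s\in\K$, and $\delta_s=-n_s$ otherwise.
\item Let $s$ be even and $L_s\leq3$. Then $\p_s$ is spanned by elementary matrices. If $L_s\leq2$ or $n_s=0$, then $\delta_s=n_s$. Otherwise $\delta_s=n_s-2$.
\item Let $s$ be even and $L_s\geq4$. Then $\delta_s\leq0$. If $L_s\geq5$ and $\p_s$ contains an elementary matrix, then $\delta_s\leq-1$.
\end{enumerate}
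In particular, $\delta_s\leq0$ unless $s\in\{2,3,4,6,2g-4,2g-2,2g-1,2g\}$.
\end{lemma}

\begin{proof}
Part (1) holds by definition. Part (2) follows from Lemma~\ref{lem:split}(2), because a matrix \eqref{eq:tent} vanishes in at most one position, and this position can be prescribed.

In (3), we have $\delta_s=4-L_s$ if $s\in\K$, and $\delta_s=-n_s$ if $s/2\notin I$. In the remaining case $\delta_s=2-n_s$, and $\p_s$ contains a matrix $T$ as in \eqref{eq:tent}. It is non-zero on at least two parts, so $n_s\geq2$. Suppose that $L_s\geq5$ and $E_{a,b}\in\p_s$. Then two of the parts have at least two positions each. So $T$ remains non-zero on at least two parts after its $(a,b)$ entry is removed, and $n_s\geq3$.
\end{proof}

We group some of the $\delta_s$ as follows:
\[ \Sigma_1=\delta_3+\delta_6+\delta_9+\delta_{12}+\delta_{2g-2},\qquad \Sigma_2=\delta_{10}+\delta_{2g-4}. \]

\begin{lemma}\label{lem:groups}
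Let $g\geq10$. Then $\Sigma_1\leq1$ and $\Sigma_2\leq0$. If $\Sigma_1=1$, then $\p$ contains $E_{3,3}$ and at least one of $E_{1,5}$ and $E_{2,4}$.
\end{lemma}

\begin{proof}
We use \eqref{eq:galois} with $t=\pm2$, noting that $-2(g-j)\equiv2j+1\pmod m$. If $\delta_{2g-4}>0$, then $\delta_{2g-4}=1$ and $E_{g-4,g}\in\p$. So $E_{1,9}\in\p$ and $\delta_{10}\leq-1$. This proves $\Sigma_2\leq0$.

The matrices $E_{1,2}$, $E_{g-2,g}$, $E_{g-1,g-1}$ lie in $\p$ if and only if $E_{2,4}$, $E_{1,5}$, $E_{3,3}$ respectively do. Hence $\delta_3+\delta_{2g-2}=n_6$. If $n_6=0$, then $\Sigma_1\leq0$. Otherwise $\delta_6=n_6-2$, and doubling the indices produces an elementary matrix in $\p_{12}$. Thus $\delta_{12}\leq-1$ and
\[ \Sigma_1\leq2n_6-3+\delta_9 . \]
If both $E_{1,5}$ and $E_{2,4}$ lie in $\p$, then $-5\sim1\sim-2\sim4\sim-8$. In that case $E_{1,8},E_{4,5}\in\p$, so $\delta_9\leq-2$. The claims about $\Sigma_1$ follow.
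\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:torelli}]
We prove \eqref{eq:goal} in two cases.

\medskip
\noindent\emph{Case 1: $1\not\sim-1$.} We verify \eqref{eq:crit2}. Here $E_{t,t}\notin\p$ for every unit $t$, so $\delta_2=\delta_{2g}=0$. Moreover, $\delta_4$ and $\delta_{2g-1}$ both equal $1$ if $1\sim-3$, and both vanish otherwise.

Let $g\geq10$. If $1\not\sim-3$, then Lemma~\ref{lem:groups} gives \eqref{eq:crit2}. If $1\sim-3$, then $3\not\sim-3$, so $\Sigma_1\leq0$. It is then enough to find one negative $\delta_s$ that does not occur in $\Sigma_1$ or $\Sigma_2$.
\begin{itemize}
\item For $g\geq12$, we have $E_{4,12}\in\p$, so $\delta_{16}\leq-1$.
\item For $g=11$, the situation does not arise, because $(-3)^{11}\equiv-1\pmod{23}$.
\item For $g=10$, multiplying by $8$ gives $8\sim-3$, so $\delta_{11}\leq-1$.
\end{itemize}

Let $g=9$. The class of $1$ is a group of squares modulo $19$, so it does not contain $-5$. As $\p$ contains no $E_{t,t}$, only $\delta_3$, $\delta_4$ and $\delta_{17}$ can be positive, and each is at most $1$. If one of them is positive, then $1\sim-2$ or $1\sim-3$. Each of $-2$ and $-3$ generates the group of squares. Hence $E_{1,8},E_{2,7}\in\p$ and $\delta_9\leq-2$, which gives \eqref{eq:crit2}.

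\medskip
\noindent\emph{Case 2: $1\sim-1$.} Write the class of $1$ as $A\cup-A$, with $A\subsetneq\{1,\dots,g\}$ of size $r$. Let $\nu$ be the number of classes that contain a unit. By \eqref{eq:galois}, each of them has size $2r$ and is stable under negation. Therefore
\[ n\geq\nu\,\frac{r(r+1)}2,\qquad \nu r\geq\frac{\varphi(m)}2 . \]
If $s\in\K$ and $s\leq g+1$, then $s-1\in A$. If $s\in\K$ and $s>g+1$, then $s-g$ lies in the class of the unit $g$. Since $2\in\K$, we obtain $1\leq h\leq2r$.

Unless $m\in\{19,21,27\}$, we have $\varphi(m)\geq20$, so $\nu\geq\lceil10/r\rceil$. Lemma~\ref{lem:crit1} then applies, by the following table.
\[
\begin{array}{c|cccccccccc}
r&1&2&3&4&5&6&7&8&9&10\\\hline
f(2r)&9&15&19&25&29&35&39&45&49&53\\
\lceil10/r\rceil\, r(r+1)/2&10&15&24&30&30&42&56&72&90&55
\end{array}
\]
For larger $r$, the inequality $r(r+1)/2\geq f(2r)$ persists because $f(2r+2)-f(2r)\leq6$.

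For $m=19$ and $m=27$, we have $\nu\geq\lceil9/r\rceil$. The same comparison works unless $(r,\nu)$ is $(3,3)$ or $(9,1)$, and in those cases $A$ consists of units.

For $m=21$, the units in $A$ form one of the sets $\{1\}$, $\{1,8\}$, $\{1,4,5\}$ and $A_0=\{1,2,4,5,8,10\}$. By \eqref{eq:galois}, a unit that carries one element of $A\cup-A$ to another lies in $A\cup -A$. So if $A$ contains a multiple of $3$, then $8\in A$. If $A$ contains two multiples of $3$, or contains $7$, then $A_0\subseteq A$.

Apart from $m=21$ with $A=\{1\}$, this leaves the possibilities below. The third column lists values of $s$ whose antidiagonal contains a pair $(a,b)$ with $a\not\sim-b$. Combined with the restrictions on $s-1$ and $s-g$ above, it gives the bound on $h$.
\[
\begin{array}{c|c|c|c|c|c}
m&A&\text{not in }\K&h\leq&f(h)\leq&n\geq\\\hline
19&\{1,7,8\}&8&5&17&18\\
27&\{1,8,10\}&11&5&17&18\\
27&\text{all units}&4\leq s\leq25,\ 3\nmid s&10&29&45\\
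21&\{1,8\}&9,14&2&9&9\\
21&\{1,4,5\}&5,6,12&3&11&12\\
21&\{1,8,a\},\ 3\mid a&9&5&17&18\\
21&A_0&5,9,11,12,14,15&5&17&21\\
21&A_0\cup\{7\}&4\leq s\leq19,\ 3\nmid s&8&25&28\\
21&A_0\cup\{3,6,9\}&8\leq s\leq17,\ s\neq14&10&29&45
\end{array}
\]
Lemma~\ref{lem:crit1} applies in each row.

Finally, let $m=21$ and $A=\{1\}$, so that a unit $t$ is equivalent only to $\pm t$. We verify \eqref{eq:crit2}. We have $\delta_2=\delta_4=\delta_{20}=1$ and $\delta_{19}=0$. Also $\Sigma_1\leq0$ by Lemma~\ref{lem:groups}, $\delta_{16}\leq0$ because $E_{6,10}\notin\p$, and $\delta_{10}\leq-1$ because $E_{5,5}\in\p$. It remains to show that $\delta_8\leq-1$. Suppose that $4\in I$. Since $E_{2,6}\notin\p$, Lemma~\ref{lem:split}(2) forces $\alpha=-2$ in \eqref{eq:tent}, and it shows that $E_{1,7}-E_{3,5}\in\p$. Lemma~\ref{lem:split}(3) then gives $E_{1,7}\in\p$, a contradiction. So $d_8=0$, and $\delta_8\leq-1$ because $E_{4,4}\in\p$.
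\end{proof}

\section{Supersingular families in a Shimura variety}\label{sec:flags}

In this section $k=\overline{\mathbb F}_p$ with $p\nmid2m$, and $W=W(k)$.

\subsection{The Dieudonn\'e module of $C_g$}\label{sec:dieudonne}

The module $M_0=H^1_{\rm dR}(C/W)$ has an eigenbasis $e_a$ for $x\mapsto\zeta_mx$. The pairing $\langle e_a,e_b\rangle$ is a unit for $b=-a$, and is zero otherwise. The crystalline Frobenius $\Phi$ is semilinear, and its kernel modulo $p$ is the Hodge filtration. Hence $\Phi e_a$ is a unit multiple of $p^{1/2+\varepsilon_a}e_{pa}$.

Let $l$ be the order of $p$ modulo $m$. It follows that $C$ is supersingular if and only if $\sum_{j=0}^{l-1}\varepsilon_{p^ja}=0$ for all $a$. This holds when $-1$ is a power of $p$ modulo $m$. If $p\equiv-1\pmod m$, then $\Phi^2M_0=pM_0$, so $C$ is superspecial.

Assume that $C$ is supersingular, and define
\[ w_a=-\frac1l\sum_{j=0}^{l-1}j\,\varepsilon_{p^ja}. \]
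These numbers satisfy
\begin{equation}\label{eq:weights}
w_{-a}=-w_a,\qquad w_{pa}=w_a-\varepsilon_a .
\end{equation}
Note that the operator $w=\mathrm{diag}(w_a)$ is a rational linear combination of the $\eta_t$.

\subsection{Integral models}\label{sec:models}

Let $(G,X)$ be a Shimura subdatum of the Siegel datum. Let $S$ be an associated smooth connected Shimura variety over $\Qb$, with a finite map to the moduli space $\A_{g,3}$ with level $3$ structure. Let $o\in S(\Qb)$ be a point whose polarized abelian variety is $\Jac(C)$. A lift of $o$ to $X$ identifies $G$ with a subgroup of $\mathrm{GSp}(H)$ that contains the Mumford--Tate group of $H$. Each of the finitely many ideals $\g$ of the $\Q$-Lie algebra $\mathrm{Lie}\,G^{\rm der}$ is then a Hodge subalgebra.

Let $\pi_\g$ be the orthogonal projection of $\End(H)$ onto $\g$ for the trace form. This is a $G$-invariant rational tensor, so it commutes with every $\ad\eta_t$. By \cite{Del}, it defines a family of absolute Hodge cycles on $S$.

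We spread everything out over a ring $R=\OO_K[1/N]$, where $K\ni\zeta_m$ is a sufficiently large number field and $N$ is a sufficiently divisible multiple of $6m\cdot\mathrm{disc}(K)$. Thus $S$ is smooth over $R$, and $o\in S(R)$ corresponds to $\Jac(C)$. Let $(\HH,\nabla,\F)$ be the first de Rham cohomology of the universal abelian scheme, with its connection and Hodge bundle. The de Rham component of $\pi_\g$ is a self-adjoint horizontal idempotent on $\End(\HH)$ that preserves the Hodge filtration. By the theorem of Blasius and Wintenberger \cite{Bla}, the $p$-adic comparison isomorphism matches the \'etale and de Rham components of a Hodge cycle on an abelian variety. Therefore the value of $\pi_\g$ at $o$ commutes with the crystalline Frobenius at every $p\nmid N$.

\begin{definition}
Let $z$ be a point of $S$ with values in a field, and let $D$ be a flag of subspaces of $\HH_z$. We write
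\[ \mathfrak t_\g(z,D)\subseteq\Hom(\F_z,\HH_z/\F_z) \]
for the intersection of the image of $\pi_\g\End(\HH_z)$ with the image of the algebra of endomorphisms that preserve $D$.
\end{definition}

Over $\C$, this is the tangent space at $\F_z$ to the intersection of two orbits in the Grassmannian. One is the orbit of the group with Lie algebra $\g_\C$, and the other is the orbit of the stabilizer of $D$.

\subsection{A horizontal flag}

The flag below records the position of a varying Dieudonn\'e lattice relative to a fixed chain of lattices. Invariants of this kind are standard in the study of isogeny classes of $p$-divisible groups; see \cite{dJO} and \cite{CV}.

\begin{proposition}\label{prop:flag}
Fix a homomorphism $R\to k$. Let $\Spec k[[t]]\to S$ be an $R$-morphism that sends the closed point to the reduction of $o$, and suppose that its generic point $z\in S(k((t)))$ is supersingular. Then $\HH_z$ has a flag $D$, stable under $\nabla_{d/dt}$, such that
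\[ \dim\mathfrak t_\g(z,D)\leq n(\g)-c(\g) \]
for every ideal $\g$ of $\mathrm{Lie}\,G^{\rm der}$.
\end{proposition}

\begin{proof}
\noindent\textbf{Construction.} As $S$ is smooth, the morphism lifts to $W[[t]]$ in such a way that $t=0$ maps to $o$. The pullback of $\HH$ is an $F$-crystal, for the Frobenius lift $t\mapsto t^p$. An $F$-crystal over $k[[t]]$ that has the same single slope at both points is isogenous to a constant one \cite[Theorem~2.7.1]{Katz}. So, after inverting $p$, the $e_a$ extend to a horizontal basis in which $\Phi$ has the same matrix as on $M_0$. The matrix of $\pi=\pi_\g$ in this basis is constant, because $\pi$ is horizontal. Hence this matrix is integral, and $\pi$ commutes with $\ad w$ and with conjugation by $\Phi$.

Let $\OO$ be the completion of $W[[t]]_{(p)}$, and let $M$ be the pullback of $\HH$ to $\OO$. Thus $M/pM=\HH_z$. For $r\in\mathbb R$, define
\[ N^r=\bigoplus_a p^{\lceil r-w_a\rceil}\OO e_a\subset M[1/p],\qquad D^r=\mathrm{im}(M\cap N^r\to M/pM). \]
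Both $M$ and $N^r$ are stable under $\nabla_{d/dt}$, so the $D^r$ form a horizontal flag $D$.

To estimate dimensions, we may replace $\OO$ by the Witt ring of an algebraic closure of $k((t))$, using $t\mapsto[t]$. Then $\Phi$ is bijective on $M[1/p]$. The lattice $M'=p\Phi^{-1}M$ is the preimage of $\F_z$ in $M$. By \eqref{eq:weights}, we have $\Phi N^r=N^{r+1/2}$.

\medskip
\noindent\textbf{The general bound.} Let $\mathfrak A$ be the order of endomorphisms of $M[1/p]$ that preserve every $N^r$. Explicitly,
\[ \mathfrak A=\bigoplus_{a,b}p^{\lceil w_b-w_a\rceil}\OO\cdot e_a\otimes e_b^* . \]
It is invariant under conjugation by $\Phi$. It is stable under $\pi$, because the matrix of $\pi$ is integral and commutes with $\ad w$.

A lattice and a lattice chain have a common adapted basis. So $M$ has a basis $f_i$ such that $N^r=\bigoplus p^{\lceil r-\lambda_i\rceil}\OO f_i$ for some real numbers $\lambda_i$. The endomorphisms that preserve $D$ are spanned by the reductions of the $f_i\otimes f_j^*$ with $\lambda_i\geq\lambda_j$. Therefore they lift to $\End(M)\cap\mathfrak A$.

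Put $\Lambda=\pi\End(M)$ and $\Lambda'=\pi\End(M')=\Phi^{-1}\Lambda\Phi$. The image of $\Lambda$ in $\Hom(\F_z,\HH_z/\F_z)$ is $\Lambda/(\Lambda\cap\Lambda')$, and it has dimension $n(\g)$. Any element of $\mathfrak t_\g(z,D)$ lifts to $\End(M)\cap\mathfrak A$. Since $\pi$ preserves the Hodge filtration, applying $\pi$ gives another lift, which lies in $\Lambda\cap\mathfrak A$. Thus $\mathfrak t_\g(z,D)$ is contained in the first of the two subspaces
\begin{equation}\label{eq:two}
\frac{\Lambda\cap\mathfrak A}{\Lambda\cap\Lambda'\cap\mathfrak A}\subseteq\frac{\Lambda}{\Lambda\cap\Lambda'},
\qquad
\frac{\Lambda'\cap\mathfrak A}{\Lambda\cap\Lambda'\cap\mathfrak A}\subseteq\frac{\Lambda'}{\Lambda\cap\Lambda'}.
\end{equation}
Conjugation by $\Phi$ maps the lattice $\pi\mathfrak A$ onto itself and carries $\Lambda'\cap\mathfrak A$ onto $\Lambda\cap\mathfrak A$. These two lattices therefore have the same colength in $\pi\mathfrak A$. So the two subspaces in \eqref{eq:two} have the same dimension.

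The lattices $\Lambda$ and $\Lambda'$ are self-dual for the trace form, being orthogonal summands of self-dual lattices. Hence the trace form pairs the two ambient spaces in \eqref{eq:two} perfectly, with values in $p^{-1}\OO/\OO$. The trace is integral on the ring $\mathfrak A$, so the two subspaces are orthogonal. We conclude that
\[ \dim\mathfrak t_\g(z,D)\leq\lfloor n(\g)/2\rfloor . \]

\medskip
\noindent\textbf{The case $\g=\spp(H)$.} Let $\ell(r)$ be the length of $N^r/(M\cap N^r)$. The corresponding lengths for $M'$ and $pM$ are $\ell(r-\frac12)$ and $\ell(r-1)$. Therefore
\[
\dim(D^r\cap\F_z)=\ell(r-1)-\ell(r-\tfrac12),\qquad
\dim\big((D^r+\F_z)/\F_z\big)=\ell(r-\tfrac12)-\ell(r).
\]
So if $r_1\geq\dots\geq r_g$ are the jumps of $D$ on $\F_z$, then its jumps on $\HH_z/\F_z$ are the $r_i-\frac12$.

On the other hand, $M$ is self-dual for the symplectic form, and \eqref{eq:weights} gives $p(N^r)^\vee=\bigcup_{r'>-r}N^{r'}$. Hence $(D^r)^\perp=\bigcup_{r'>-r}D^{r'}$. As $\F_z$ is Lagrangian, the jumps on $\HH_z/\F_z$ are also the $-r_i$. Comparing the two lists gives $r_i+r_{g+1-i}=\frac12$.

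Choose a basis $v_i$ of $\F_z$ with $v_i\in D^{r_i}$. If $\xi$ preserves $D$ and $i+j\leq g+1$, then $r_i+r_j>0$, and so $\langle\xi v_i,v_j\rangle=0$. Thus $\mathfrak t_\g(z,D)$ consists of symmetric matrices supported in the range $i+j\geq g+2$. These form a space of dimension $\lfloor g^2/4\rfloor$.
\end{proof}

\section{Isolated supersingular curves}\label{sec:proof}

We use the following special case of the Ax--Schanuel theorem.

\begin{theorem}[{\cite[Theorem~1.1]{MPT}}]\label{thm:AS}
Let $S_1=\Gamma_1\backslash X_1$ be a connected Shimura variety, with compact dual $\check X_1$. Consider a non-constant holomorphic map from a disc to $X_1$ whose image in $S_1$ lies in no proper weakly special subvariety. Let $Y_1\subseteq\check X_1$ and $Z_1\subseteq S_1$ be the Zariski closures of its images. Then
\[ \dim Y_1+\dim Z_1\geq\dim S_1+1 . \]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
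Let $\M$ be the moduli scheme of curves of genus $g$ with level $3$ structure, and choose a level structure on $C$. Fix a place of $\Qb$ above each prime. Suppose that the theorem is false. Then for infinitely many $p$ there is a closed irreducible curve $Y_p\subset\M_{\overline{\mathbb F}_p}$ that passes through $C$ and parametrizes supersingular curves.

\medskip
\noindent\textbf{Step 1: a variety in characteristic $0$.} Choose a minimal closed subset $Z_0\subseteq\M_{\Qb}$ whose reduction contains $Y_p$ for infinitely many $p$, and discard the other primes. Then $Z_0$ is irreducible and contains $C$. Let $S$ be the connected Shimura variety attached to the generic Mumford--Tate group $G$ of $Z_0$. Let $Z$ be an irreducible component of $Z_0\times_{\A_{g,3}}S$ that surjects onto $Z_0$. The map $Z\to Z_0$ is finite, and $Z\to S$ is quasi-finite by the Torelli theorem.

For large $p$, we replace $Y_p$ by an irreducible curve above it in the reduction of $Z$. Only finitely many points of $Z$ lie above $C$. After discarding more primes, we may assume that every $Y_p$ passes through the reduction of the same such point $o$. We also write $o$ for its image in $S$. Spread out $Z$ and $S$ over a ring $R\subset K$ as in Section~\ref{sec:models}. By minimality, a given proper closed subset of $Z$ contains $Y_p$ in its reduction for only finitely many $p$.

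\medskip
\noindent\textbf{Step 2: a holomorphic disc.} Choose a point above $o$ on the normalization of $Y_p$, and a uniformizer $t$ there. This gives a point $z_p$ of $Z$ over the differential field $(\overline{\mathbb F}_p((t)),d/dt)$. Its derivative is non-zero, because the normalization is birational. Proposition~\ref{prop:flag} provides a horizontal flag in $\HH_{z_p}$.

Take the ultraproduct of these differential fields along a non-principal ultrafilter. It is a differential field $\Omega$ of characteristic $0$ whose constants contain $K$. Work on an affine neighborhood of $o$ where $\HH$ and $\F$ are free. By \L o\'s's theorem, we obtain a point $z\in Z(\Omega)$ with non-zero derivative, and a horizontal flag $D$ in $\HH_z$, such that
\begin{equation}\label{eq:tangent}
\dim\mathfrak t_\g(z,D)\leq n(\g)-c(\g)\qquad\text{for every ideal }\g\subseteq\mathrm{Lie}\,G^{\rm der}.
\end{equation}
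By the last sentence of Step~1, $z$ is a generic point of $Z$ over $K$.

The pair $(z,D)$ is defined over a finitely generated differential extension of $K$. By Seidenberg's embedding theorem \cite{Sei}, this extension embeds over $K$ into the differential field of meromorphic functions on a disc. It is countable, so we may center the disc at a point where none of its non-zero elements has a zero or a pole. After shrinking the disc, we obtain a non-constant holomorphic map $\gamma\colon\mathbb D\to Z(\C)$ and a flat flag $D$ in $\gamma^*\HH$ with the following properties:
\begin{itemize}
\item the point $\gamma(0)$ is generic in $Z$ over $\Qb$;
\item inequality \eqref{eq:tangent} holds at $\gamma(0)$;
\item each member of $D$ meets $\gamma^*\F$ in constant dimension.
\end{itemize}
Trivialize $\gamma^*\HH$ by flat sections. The last property says that the period point of $\gamma$ stays in a single orbit $\Sigma$ of the stabilizer of $D$ in $\mathrm{GL}_{2g}(\C)$.

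\medskip
\noindent\textbf{Step 3: Ax--Schanuel.} Special subvarieties are defined over $\Qb$, so the image of $\gamma(0)$ is Hodge generic in $S$. Consider the smallest weakly special subvariety of $S$ that contains the image of $\gamma$. Its generic Mumford--Tate group is $G$. By \cite[Sections~3 and~4]{Moo}, it is the image of $X_1\times\{x_2\}$, for a decomposition $G^{\rm ad}=G_1\times G_2$ over $\Q$ and the corresponding decomposition $X^+=X_1\times X_2$. Put $\g=\mathrm{Lie}\,G_1$, so that $\dim X_1=n(\g)$.

The period point of $\gamma$ lies in $\Sigma\cap\check X_1$. The tangent space of this intersection at the period point of $\gamma(0)$ is $\mathfrak t_\g(\gamma(0),D)$. By \eqref{eq:tangent}, the Zariski closure of the period image therefore has dimension at most $n(\g)-c(\g)$. Since $Z\to S$ is quasi-finite, Theorem~\ref{thm:AS} shows that the Zariski closure of $\gamma(\mathbb D)$ in $Z_\C$ has dimension at least $c(\g)+1$.

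\medskip
\noindent\textbf{Step 4: return to $C$.} The projection to $G_2$ induces a morphism $Z\to S_2$ over $\Qb$, where $S_2$ is an arithmetic quotient of $X_2$, possibly a point. It is constant on $\gamma(\mathbb D)$. So its fiber has dimension at least $c(\g)+1$ at the generic point $\gamma(0)$. By upper semicontinuity of fiber dimension, the same holds at $o$.

The map $X_2\to S_2$ has discrete fibers. Hence the germ at $o$ of the fiber of $Z\to S_2$ has its periods in the $G_1$-orbit of the Hodge structure of $C$. This germ maps finitely to the Kuranishi space of $C$, with image in $\mathcal T^{-1}(\g^{-1,1})$. Therefore $d(\g)\geq c(\g)+1$, which contradicts Proposition~\ref{prop:torelli}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The curve $C_g$ has the automorphism $(x,y)\mapsto(\zeta_mx,-y)$ of order $4g+2$. It is superspecial for odd $p\equiv-1\pmod m$ by Section~\ref{sec:dieudonne}. So Theorem~\ref{thm:main} gives (2). Part (1) follows from (2), Dirichlet's theorem, and the positivity of \eqref{eq:expected} for $2\leq g\leq8$.

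For (3), choose distinct primes $m_1,\dots,m_j$ larger than $\max(b,18)$. If $p$ is a non-square modulo $m_i$, then $-1$ is a power of $p$ modulo $m_i$. For all but finitely many such $p$, Theorem~\ref{thm:main} applies with $2g+1=m_i$. The set of primes in (3) thus has lower density at least $1-2^{-j}$, and $j$ is arbitrary.
\end{proof}

\begin{remark}
A supersingular curve with complex multiplication need not be isolated when the characteristic is small compared with the genus. For odd $p$, the Fermat curve of degree $p+1$ is the member $t=0$ of the family $y^p-y=x^{p+1}+tx^2$, and every curve in this family is supersingular \cite{GV92}.
\end{remark}

\noindent\textbf{Question.} Can $p_0(g)$ be bounded by a polynomial in $g$? For a fixed prime $p$, does $\Mss$ have isolated points for infinitely many $g$?

\end{document}
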